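\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in, footskip=1cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\eps{\varepsilon}
\def\bfphi{{\boldsymbol \varphi}}
\def\bfalp{{\boldsymbol \alpha}}
\def\Z{{\mathbb Z}} \def\R{{\mathbb R}}
\def\cA{{\mathcal A}} \def\cK{{\mathcal K}} \def\cG{{\mathcal G}}
\DeclareMathOperator{\card}{card}

\begin{document}
\title[Exponential sums linear in one variable]{Sharp estimates for exponential sums\\ linear in one variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $\varphi_1,\ldots ,\varphi_k$ be integral polynomials whose degrees are distinct and sum to $D$. We prove the main conjecture
\[
\int_{[0,1)^k}\biggl| \sum_{1\le h,z\le X}e\bigl( h\varphi_1(z)\alpha_1+\ldots +h\varphi_k(z)\alpha_k\bigr)\biggr|^s\d\bfalp \ll X^\eps \bigl( X^s+X^{2s-D-k}\bigr)
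\]
for $s\le (0.3-o(1))D$ and for $s\ge (1.582+o(1))D$. For a single polynomial of degree $d$, the number of variables needed in the circle method thereby falls from order $d^2$ to order $d$. We also prove Weyl's inequality for these sums with the best possible exponent $1/d$. Both results come from a sharp bound for the number of points of a polynomial curve in a generalised arithmetic progression. This we obtain by a determinant method in which the modulus is selected using Ramsey's theorem.
\end{abstract}

\maketitle

\section{Introduction}
Decoupling and efficient congruencing have settled the main conjecture for Vinogradov's system \cite{BDG2016, Woo2019}. Wooley \cite{Woo2026, Woo2026a, Woo2026b} has lately extended this success to certain systems that fall just short of translation-dilation invariance. For sparse systems of large degree, these methods have two weaknesses. They give square-root cancellation in a range that does not grow with the degrees. They also reach the expected bound for large moments only when the number of variables is of the order of the square of the largest degree. In this paper we overcome both weaknesses for the bivariate exponential sums studied in \cite{Woo2026b}.\par

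Consider polynomials $\varphi_j\in \Z[t]$ $(1\le j\le k)$ having degrees $0\le d_1<\ldots <d_k$, with $d_k\ge 1$, and write
\[
D=d_1+\ldots +d_k.
\]
Put $e(\theta)={\rm e}^{2\pi {\rm i}\theta}$, and define
\[
B_{s,k}(X;\bfphi)=\int_{[0,1)^k}\biggl| \sum_{1\le h\le X}\sum_{1\le z\le X}e\bigl( h\varphi_1(z)\alpha_1+\ldots +h\varphi_k(z)\alpha_k\bigr)\biggr|^s\d\bfalp .
\]
The assumption that the degrees are distinct costs nothing. Any system with non-zero Wronskian acquires this property after a unimodular change of variables, and such a change preserves the mean value. The main conjecture asserts that for all $s>0$ one has
\begin{equation}\label{1.1}
B_{s,k}(X;\bfphi)\ll X^\eps \bigl( X^s+X^{2s-D-k}\bigr) .
\end{equation}
The two terms arise from the diagonal solutions and from a neighbourhood of $\bfalp=\mathbf 0$, and they balance when $s=D+k$.\par

Wooley \cite{Woo2026b} proves \eqref{1.1} for all $s$ when $\bfphi$ is $(1,t,\ldots ,t^{k-1})$ or $(t,\ldots ,t^k)$, improving on work of Brandes and Wooley \cite{BW2017}. For general $\bfphi$ he obtains \eqref{1.1} when $s\le k(k+1)/2$. By supplying the missing degrees, one also deduces \eqref{1.1} from his work once $s$ exceeds roughly $d_k^2/2$. Our first theorem gives ranges having the correct order of magnitude for every system.

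\begin{theorem}\label{theorem1.1}
There is an absolute constant $C\ge 1$ such that the estimate \eqref{1.1} holds whenever
\[
0<s\le \Bigl\lfloor \frac{3D}{10}\Bigr\rfloor -k\quad \text{or}\quad s\ge \frac{\rm e}{{\rm e}-1}D+C\sqrt{kD\log (2D)}.
\]
\end{theorem}

Here ${\rm e}/({\rm e}-1)=1.5819\ldots $. Since $k\le 2\sqrt{D}$, the secondary terms are $o(D)$ uniformly in $\bfphi$. The theorem is unconditional, but it does not prove the whole of the main conjecture, because it leaves open the moments between these two ranges.\par

The gain over earlier work is greatest for a single monomial, and here we record a Diophantine consequence. Let $R_{s,d}(n;X)$ denote the number of solutions of
\[
h_1z_1^d+\ldots +h_sz_s^d=n,
\]
with $1\le h_i,z_i\le X$.

\begin{theorem}\label{theorem1.2}
Let $d\ge 2$ and $s$ be integers with $s\ge \frac{\rm e}{{\rm e}-1}d+C\sqrt{d\log (2d)}+1$. Then for some $\delta>0$ one has, uniformly in $n$,
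\[
R_{s,d}(n;X)=\mathfrak S(n)\mathfrak J(nX^{-d-1})X^{2s-d-1}+O(X^{2s-d-1-\delta}).
\]
The singular series and singular integral, which are defined in \eqref{5.6}, satisfy $\mathfrak S(n)\asymp 1$ and $\mathfrak J(t)>0$ for $0<t<s$.
\end{theorem}

The main conjecture would give this formula for $s\ge d+2$, while \cite{Woo2026b} gives it for $s$ of size about $d^2/2$. The variables are unrestricted. This contrasts with the recent linear bound of Chow and Dietmann \cite{CD2026} in Waring's problem, which uses variables with prescribed factorisations and gives a lower bound for the number of representations. Our method relies on the linear variable $h$, however, and says nothing about Waring's problem itself.\par

For pointwise estimates we obtain the optimal exponent.

\begin{theorem}\label{theorem1.3}
Let $\psi\in \R[t]$ have degree $d\ge 2$ and leading coefficient $\alpha$. Suppose that $a\in \Z$ and $q\in \mathbb N$ are coprime with $|\alpha-a/q|\le q^{-2}$. For $H\ge 1$, put
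\[
\Theta=q^{-1}+H^{-1}+X^{-d}+qH^{-1}X^{-d}.
\]
Then
\begin{equation}\label{1.2}
\card \{ 1\le z\le X:\| \psi(z)\|\le H^{-1}\} \ll X^{1+\eps}\Theta^{1/d}
\end{equation}
and
\begin{equation}\label{1.3}
\sum_{1\le z\le X}\biggl| \sum_{1\le h\le H}e(h\psi(z))\biggr| \ll HX^{1+\eps}\Theta^{1/d}.
\end{equation}
The implicit constants depend only on $d$ and $\eps$.
\end{theorem}

The example $\psi(z)=(z/p)^d$, with $p^d\le \min\{H,X^d\}$, shows that the exponent $1/d$ cannot be increased. Arguments based on Vinogradov's mean value theorem give exponents of order $1/d^2$. For instance, let $f\in \Z[t]$ have degree $d$ and leading coefficient coprime to $m$. By \eqref{1.2}, the congruence $y\equiv f(x)\pmod{m}$ has
\[
O\bigl( X^{1+\eps}(X/m)^{1/d}+X^{1/d+\eps}\bigr)
\]
solutions in any square of side $X\le m$. Kerr and Mohammadi \cite{KM2021}, building on \cite{CGOS2012}, have the exponent $2/(d(d+1))$ in the first term.\par

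These theorems all rest on a counting lemma whose simplest consequence is the following. A generalised arithmetic progression of rank $n$ in $\Z^k$ is a set
\[
\cG=\{ \mathbf a_0+h_1\mathbf a_1+\ldots +h_n\mathbf a_n:1\le h_i\le L_i\},
\]
with $\mathbf a_i\in \Z^k$ and $L_i\in \mathbb N$. Write $\bfphi(z)=(\varphi_1(z),\ldots ,\varphi_k(z))$.

\begin{theorem}\label{theorem1.4}
For every generalised arithmetic progression $\cG\subset \Z^k$ of rank $n$, one has
\[
\card \{ 1\le z\le X:\bfphi(z)\in \cG\} \ll X^\eps \card(\cG)^{1/D}.
\]
The implicit constant depends only on $D$, $n$ and $\eps$.
\end{theorem}

The exponent is sharp, as one sees by taking $\cG$ to be a box. When $k=1$ and either $n=1$ or $D\le 2$, the bound follows from divisor function estimates (compare \cite{BD2018}). As far as we know, it is new already for cubes in progressions of rank two. Rudin's problem on squares in progressions \cite{BGP1992, Rud1960} asks for a bound of this shape that is independent of $X$, and we do not address that question.\par

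The counting lemma is proved in \S2. The argument is a version of the determinant method of Bombieri and Pila \cite{BP1989} and Heath-Brown \cite{HB2002}, with monomial orders used as in Broberg \cite{Bro2004}. The choice of monomials is that of Coppersmith's method \cite{Cop1997}. The usual difficulty with such arguments is that they confine the points to an auxiliary variety about which one knows little. We avoid it by arranging that the polynomials vanishing on a congruence class are the same for many moduli. Salberger \cite{Sal2023} compares auxiliary hypersurfaces for neighbouring moduli to related effect.\par

We deduce Theorems \ref{theorem1.3} and \ref{theorem1.4} in \S3. In \S\S4 and 5 we treat small and large moments respectively. Here we regard the variables $h_i$ as ranging over a lattice, as Browning and Heath-Brown \cite{BHB2020} do in the quadratic case, and we show that this lattice seldom has an excess of short vectors. Theorem \ref{theorem1.2} is proved at the end of \S5. Vinogradov's mean value theorem is not used anywhere.\par

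Throughout, $X$ is a large integer. Statements containing $\eps$ hold for every $\eps>0$, and $\eps$ may change from line to line except within the proof of Lemma \ref{lemma2.2}. Unless stated otherwise, implicit constants may depend on $\eps$, $s$ and $\bfphi$. We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer, and $|\mathbf h|$ for $\max |h_i|$.

\section{An auxiliary counting theorem}
We begin with the selection of moduli. Given a set of integers $\cA$ and an element $z_0\in \cA$, write
\[
\cA_q=\{ z\in \cA: \text{$z\equiv z_0\ ({\rm mod}\ q)$ and $z\ne z_0$}\}.
\]

\begin{lemma}\label{lemma2.1}
Let $M<T<K$ be natural numbers, and let $P$ be large in terms of $K$. Let $\cA$ be a finite set of at least $(2P)^{T+1}$ integers. Let $V$ be a real vector space of dimension less than $M$, equipped with a linear map to the space of real functions on $\cA$. Then there exist $z_0\in \cA$, a set $\mathcal S$ of $K$ primes in $(P,2P]$, an integer $\nu$ with $T-M\le \nu<T$, and a subspace $I\subseteq V$, with the following property. Whenever $q$ is a product of $\nu$ distinct primes from $\mathcal S$, the set $\cA_q$ is non-empty, and $I$ is precisely the space of elements of $V$ that vanish on $\cA_q$.
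\end{lemma}

\begin{proof} Let $w$ be a constant that is large in terms of $K$, and take $w$ primes in $(P,2P]$. Consider the products $q$ of at most $T$ distinct such primes. For each $q$, at most $(2P)^T$ elements of $\cA$ are alone in their residue class modulo $q$. Since $2^w(2P)^T<\card(\cA)$, we may choose $z_0$ so that all of the sets $\cA_q$ are non-empty.\par

Let $I_q$ be the space of elements of $V$ vanishing on $\cA_q$. Note that $I_q\subseteq I_{q'}$ when $q\mid q'$. Colour each set of at most $T$ of our primes by the dimension of the corresponding space $I_q$. By $T$ applications of Ramsey's theorem, there is a set $\mathcal S$ of $K$ primes within which this dimension depends only on the number $\nu$ of primes dividing $q$. Call it $f(\nu)$. The function $f$ is non-decreasing and takes at most $M$ values. Hence $f(\nu)=f(\nu+1)$ for some $\nu$ with $T-M\le \nu<T$.\par

Suppose that $q$ and $q'$ are products of $\nu$ primes from $\mathcal S$ that differ in one prime. Then $I_q$ and $I_{q'}$ both lie in $I_{[q,q']}$, and all three spaces have the same dimension. Thus $I_q=I_{q'}$. Any two products of $\nu$ primes from $\mathcal S$ are joined by a chain of such exchanges, and the lemma follows.
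\end{proof}

The next lemma is the counting result on which the paper depends.

\begin{lemma}\label{lemma2.2}
Let $d\ge 1$ and $n\ge 0$. Suppose that $\varphi\in \R[t]$ has degree $d$, and that $\psi_1,\ldots ,\psi_n\in \R[t]$ have degree less than $d$. Let $c_1,\ldots ,c_n\in \R$ and $Y_0,\ldots ,Y_n\ge 1$. Denote by $\cA$ the set of integers $z\in [1,X]$ for which there are integers $y_0,\ldots ,y_n$ with
\begin{equation}\label{2.1}
1\le y_0\le Y_0,\qquad |y_i-y_0\psi_i(z)|\le Y_i\quad (1\le i\le n)
\end{equation}
and
\begin{equation}\label{2.2}
y_0\varphi(z)=c_1y_1+\ldots +c_ny_n.
\end{equation}
Then
\[
\card(\cA)\ll X^\eps (Y_0Y_1\cdots Y_n)^{1/d},
\]
where the implicit constant depends only on $d$, $n$ and $\eps$.
\end{lemma}

\begin{proof} We may suppose that each $Y_i$ is at most $X^d$, since otherwise the bound is trivial. We may also suppose that the coefficients of the $\psi_i$ lie in $[0,1)$. To arrange this, subtract from $y_i$ the product of $y_0$ and a suitable integral polynomial in $z$ of degree less than $d$, and adjust the lower order terms of $\varphi$. For each $z\in \cA$ we fix one solution $y_i=y_i(z)$ of \eqref{2.1} and \eqref{2.2}. Then $y_i(z)\ll X^{2d}$.\par

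We work with real polynomials in $\xi,\eta_1,\ldots ,\eta_n$. Such a polynomial $g$ defines a function on $\cA$ through
\[
g[z]=g\bigl( z,y_1(z)/y_0(z),\ldots ,y_n(z)/y_0(z)\bigr).
\]
Give the monomial $\xi^b\eta_1^{e_1}\cdots \eta_n^{e_n}$ the weight $b+d(e_1+\ldots +e_n)$, and let $V_j$ be the span of the monomials of weight at most $j$. Put $L=d\lceil 1/\eps\rceil$, and choose $i_0$ with $2^{i_0}>(i_0L+1)^{n+1}$. Define
\[
N_0=i_0L,\qquad M=(N_0+1)^{n+1}+1\qquad \text{and}\qquad P=X^{\eps/(M+2)}.
\]
We may assume that $\card(\cA)\ge (2P)^{M+2}$. The integer $T$ with
\[
(2P)^{T+1}\le \card(\cA)<(2P)^{T+2}
\]
then satisfies $M<T\ll 1$. Apply Lemma \ref{lemma2.1} with $V=V_{N_0}$ and
\[
K=T+\lceil 4M(M+2)N_0/\eps \rceil .
\]
Call $q$ admissible when it is a product of $\nu$ distinct primes from $\mathcal S$. Every admissible $q$ satisfies
\begin{equation}\label{2.3}
\card(\cA)\ll P^{M+2}q=X^\eps q.
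\end{equation}

\par Let $r_j$ be the dimension of the image of $V_j$ in $V/I$. Then $1=r_0\le r_1\le \ldots \le r_{N_0}<2^{i_0}$. Hence there is a multiple $N$ of $L$, with $L\le N\le N_0$, such that $r_N\le 2r_{N-L}$. Write
\begin{equation}\label{2.4}
r=r_N\quad \text{and}\quad \Sigma=r_0+\ldots +r_{N-1},\quad \text{so that}\quad \Sigma\ge Lr/2.
\end{equation}
We construct two bases of $V_N$ modulo $I$. The first will show that a certain determinant is small, and the second that it is divisible by $q^\Sigma$.\par

Order the monomials by weight, then by the exponent of $\xi$, and then lexicographically. Call a monomial in $V_N$ standard if it is not congruent modulo $I$ to a linear combination of smaller monomials. For $j\le N$, the standard monomials of weight at most $j$ form a basis of $V_j$ modulo $I$, so there are $r_j$ of them. The order respects multiplication, and $I$ is defined by vanishing on a set. Therefore every divisor of a standard monomial is standard. By \eqref{2.2}, the monomial $\xi^d$ is not standard.\par

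Let $m_1,\ldots ,m_r$ be the standard monomials. Each has the shape $\xi^b\eta_1^{e_1}\cdots \eta_n^{e_n}$ with $b<d$, and we attach to it the non-negative integer $e_0=N/d-(e_1+\ldots +e_n)$. Suppose that $1\le u\le N/d$. When $i\ge 1$, division by $\eta_i^u$ shows that at most $r_{N-ud}$ standard monomials have $e_i\ge u$. A standard monomial with $e_0\ge u$ has weight at most $N-(u-1)d$, so there are at most $r_{N-(u-1)d}$ of these. Since the $r_j$ are non-decreasing, the sum of the $r_{N-ud}$ over $u$ is at most $\Sigma/d$. Summing over the standard monomials, we therefore have
\begin{equation}\label{2.5}
\sum e_0\le r+\Sigma/d\qquad \text{and}\qquad \sum e_i\le \Sigma/d\quad (1\le i\le n).
\end{equation}

\par For the second basis, consider the decreasing chain of spaces $(\xi-z_0)^jV_{N-j}$ $(0\le j\le N)$. The function $z-z_0$ vanishes nowhere on $\cA_q$, so the $j$-th of these spaces has dimension $r_{N-j}$ modulo $I$. Choose a basis of the last space modulo $I$, and extend it successively through the chain. We obtain a basis $g_1,\ldots ,g_r$ of $V_N$ modulo $I$ in which $g_l$ is the product of $(\xi-z_0)^{j_l}$ and a monomial, and
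\begin{equation}\label{2.6}
j_1+\ldots +j_r=\sum_{j=1}^Nr_{N-j}=\Sigma .
\end{equation}
Let $\kappa\ne 0$ be the determinant of the change of basis from the $m_l$ to the $g_l$. The essential point is that $\kappa$ does not depend on $q$.\par

When $q$ is admissible, the $m_l$ are linearly independent as functions on $\cA_q$. We may thus choose $z_1,\ldots ,z_r\in \cA_q$ so that the first of the determinants
\[
\Delta_q=\det \bigl( y_0(z_i)^{N/d}m_l[z_i]\bigr)_{1\le i,l\le r}\quad \text{and}\quad \Delta_q'=\det \bigl( y_0(z_i)^{N/d}g_l[z_i]\bigr)_{1\le i,l\le r}
\]
is non-zero. All of the entries are integers of size $O(X^{3N})$. We have $\Delta_q'=\kappa \Delta_q$, and \eqref{2.6} shows that $q^\Sigma\mid \Delta_q'$. By considering any one admissible modulus, we see that $\kappa$ is a rational number with numerator $O(X^{3MN_0})$. This numerator has at most $K-T$ prime factors exceeding $P$. Consequently there is an admissible $q$ coprime to it, and for this modulus we have $q^\Sigma\mid \Delta_q$.\par

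It remains to bound $\Delta_q$. Replacing each $\eta_i$ by $\eta_i-\psi_i(\xi)$ in $m_l$ changes $m_l$ by a polynomial of smaller weight. Modulo $I$, this polynomial is a linear combination of standard monomials of smaller weight. These replacements therefore amount to a unitriangular change of basis, and they leave $\Delta_q$ unchanged. The entries now have the shape
\[
z^by_0^{e_0}\prod_{i=1}^n(y_i-y_0\psi_i(z))^{e_i},
\]
with $b<d$. It follows from \eqref{2.1} and \eqref{2.5} that
\[
q^\Sigma\le |\Delta_q|\le r!\,X^{dr}Y_0^r(Y_0Y_1\cdots Y_n)^{\Sigma/d}.
\]
Since $Y_0\le X^d$, we deduce from \eqref{2.4} that $q\ll X^{4\eps}(Y_0Y_1\cdots Y_n)^{1/d}$. By \eqref{2.3}, this proves the lemma with $5\eps$ in place of $\eps$.
\end{proof}

\section{Sharp pointwise estimates}
We recall some geometry of numbers (see \cite[Chapters V and VIII]{Cas1959} and \cite[\S3.5]{TV2006}). Let $\Gamma$ be a lattice of rank $n$. Let $\cK$ be a compact symmetric convex body in its real span, with successive minima $\lambda_1,\ldots ,\lambda_n$. Then, with constants depending only on $n$, one has
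\begin{equation}\label{3.1}
\lambda_1\cdots \lambda_n{\rm vol}(\cK)\asymp \det \Gamma \qquad \text{and}\qquad \card(\Gamma\cap \cK)\asymp \prod_{i=1}^n\max\{1,\lambda_i^{-1}\}.
\end{equation}
In particular, dilating $\cK$ by a bounded factor changes $\card(\Gamma\cap \cK)$ by a bounded factor. Moreover, $\Gamma$ has a basis whose coordinate forms $\ell_1,\ldots ,\ell_n$ satisfy $\ell_i\ll \lambda_i^{-1}$ on $\cK$. Thus there are numbers $Y_i\ge 1$ with
\begin{equation}\label{3.2}
|\ell_i|\le Y_i\ \text{on $\cK$}\qquad \text{and}\qquad Y_1\cdots Y_n\ll \card(\Gamma\cap \cK).
\end{equation}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
Let $\cK$ be the set of $(u,v)\in \R^2$ with $|u|\le X^d$ and $|\alpha u-v|\le H^{-1}$. Among any $q$ consecutive integers $u$, there are $O(1+q/H)$ with $\|\alpha u\|\le H^{-1}$. Hence
\[
\card(\Z^2\cap \cK)\ll (1+X^d/q)(1+q/H)=X^d\Theta .
\]
Take $\ell_1$ and $\ell_2$ as in \eqref{3.2}, and write $\psi(t)=\alpha t^d+\psi_0(t)$. If $y\in \Z$ and $|\psi(z)-y|\le H^{-1}$, then $(z^d,y-\psi_0(z))\in \cK$. The integers $y_i=\ell_i(z^d,y)$ therefore satisfy
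\[
|y_i-\ell_i(0,1)\psi_0(z)|\le Y_i\quad (i=1,2).
\]
Also, $z^d$ is a fixed linear combination of $y_1$ and $y_2$. The bound \eqref{1.2} now follows from Lemma \ref{lemma2.2} with $Y_0=1$.\par

The inner sum in \eqref{1.3} has modulus at most $\min\{H,(2\|\psi(z)\|)^{-1}\}$. Apply \eqref{1.2} with each power of two $J\le H$ in place of $H$. The left hand side of \eqref{1.3} is then seen to be
\[
\ll X^{1+\eps}\sum_J J(\Theta H/J)^{1/d}\ll HX^{1+\eps}\Theta^{1/d}.\qedhere
\]
\end{proof}

For the mean value estimates we need a version of Theorem \ref{theorem1.4} that allows a multiplier.

\begin{lemma}\label{lemma3.1}
Let $\Gamma$ and $\cK$ be as above, let $\pi:\Gamma\rightarrow \Z^k$ be a homomorphism, and let $Y\ge 1$. Denote by $A$ the number of integers $z\in [1,X]$ such that $y\bfphi(z)\in \pi(\Gamma\cap \cK)$ for some integer $y$ with $1\le y\le Y$. Then
\[
A\ll X^\eps \biggl( \frac{Y^k\card(\Gamma\cap \cK)}{\card(\ker \pi\cap \cK)}\biggr)^{1/D},
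\]
where the implicit constant depends only on $D$, $n$ and $\eps$.
\end{lemma}

\begin{proof} Extend the components $\pi_1,\ldots ,\pi_k$ of $\pi$ to real linear forms. Let $\Gamma_j$ be the sublattice on which $\pi_1,\ldots ,\pi_j$ vanish, with $\Gamma_0=\Gamma$, and put $n_j=\card(\Gamma_j\cap \cK)$. We shall show that
\begin{equation}\label{3.3}
A^{d_j}\ll X^\eps Yn_{j-1}/n_j\quad (1\le j\le k).
\end{equation}
The lemma follows on multiplying these bounds together. Since \eqref{3.3} is trivial when $d_j=0$, we suppose that $d_j\ge 1$.\par

Let $E$ be the real span of $\Gamma_{j-1}$, and let $F$ be that of $\Gamma_j\cap \cK$. Write $\overline{\Gamma}$ and $\overline{\cK}$ for the images of $\Gamma_{j-1}$ and $\cK\cap E$ in $E/F$. The space $F$ has a basis contained in $\Gamma_j\cap \cK$. Therefore each point of $\overline{\Gamma}\cap \overline{\cK}$ lifts to a point of $\Gamma_{j-1}\cap (n+1)\cK$. Adding the elements of $\Gamma_j\cap \cK$ to these lifts, we find that
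\[
n_j\card(\overline{\Gamma}\cap \overline{\cK})\le \card(\Gamma_{j-1}\cap (n+2)\cK)\ll n_{j-1}.
\]
Now apply \eqref{3.2} to $\overline{\Gamma}$. We obtain linear forms $\ell_1,\ldots ,\ell_m$ on $E$ that are integral on $\Gamma_{j-1}$ and have common kernel $F$. They satisfy $|\ell_i|\le Y_i$ on $\cK\cap E$, where $Y_i\ge 1$ and $Y_1\cdots Y_m\ll n_{j-1}/n_j$.\par

We extend $\ell_i$ to the span of $\Gamma$ in two ways. Since $\Gamma_{j-1}$ is a primitive sublattice, there is an extension $\ell_i'$ that is integral on $\Gamma$. By the Hahn--Banach theorem, there is an extension $\ell_i''$ with $|\ell_i''|\le Y_i$ on $\cK$. Since $\pi_j$ vanishes on $F$, there are real numbers $c_i$ for which $\pi_j-\sum c_i\ell_i'$ vanishes on $E$. The forms $\ell_i'-\ell_i''$ also vanish on $E$. All of these forms are therefore linear combinations of $\pi_1,\ldots ,\pi_{j-1}$.\par

Suppose that $\pi(\mathbf v)=y\bfphi(z)$ with $\mathbf v\in \Gamma\cap \cK$, and put $y_i=\ell_i'(\mathbf v)$. Then
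\[
|y_i-y\psi_i(z)|\le Y_i\quad (1\le i\le m)\qquad \text{and}\qquad y(\varphi_j(z)-\psi_0(z))=\sum_{i=1}^mc_iy_i,
\]
where $\psi_0,\ldots ,\psi_m$ are fixed linear combinations of $\varphi_1,\ldots ,\varphi_{j-1}$. These have degree less than $d_j$, and so \eqref{3.3} follows from Lemma \ref{lemma2.2}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.4}]
Take $\Gamma=\Z^{n+1}$ and $\pi(\mathbf h)=h_0\mathbf a_0+\ldots +h_n\mathbf a_n$. Let $\cK$ be the box defined by $|h_0|\le 1$ and $|h_i|\le L_i$ $(1\le i\le n)$. Two representations of the same element of $\cG$ differ by an element of $\ker \pi\cap \cK$. Hence
\[
\card(\Gamma\cap \cK)\ll L_1\cdots L_n\le \card(\cG)\card(\ker \pi\cap \cK),
\]
and the theorem follows from Lemma \ref{lemma3.1} with $Y=1$.
\end{proof}

\section{Sharp estimates for small moments}
Until the proof of Theorem \ref{theorem1.1}, we take $s$ to be a natural number. Given integers $z_1,\ldots ,z_s\in [1,X]$ and $0\le j\le s$, let $\Lambda_j$ be the lattice of $\mathbf h\in \Z^j$ with
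\[
h_1\bfphi(z_1)+\ldots +h_j\bfphi(z_j)=\mathbf 0.
\]
We call its elements relations, and we regard $\Z^j$ as a subset of $\Z^s$ by appending zeros. Let $\tau_j(H)$ be the number of $\mathbf h\in \Lambda_j$ with $|\mathbf h|\le H$. At most $\tau_{j-1}(2H)$ of these share any given value of $h_j$. Thus, for $H\ge 1$, we have
\begin{equation}\label{4.1}
\tau_j(H)\ll H\tau_{j-1}(H).
\end{equation}
Let $W_j$ be the lattice of integral points in the real span of those $\mathbf h\in \Lambda_j$ having $|\mathbf h|\le X$. Write $r_j$ for its rank and $B_j$ for its determinant, the zero lattice having determinant $1$. By \eqref{3.1}, we have $1\le B_j\ll X^s$ and
\begin{equation}\label{4.2}
\tau_j(X)\asymp X^{r_j}/B_j.
\end{equation}
Finally, let $U_s(X)$ be the sum of $\tau_s(X)$ over all tuples $\mathbf z$.

\begin{lemma}\label{lemma4.1}
One has $B_{s,k}(X;\bfphi)\ll (\log X)^sU_s(X)$.
\end{lemma}

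\begin{proof} The Fej\'er kernel $J^{-1}|\sum_{1\le h\le J}e(h\theta)|^2$ is $\gg J$ when $\|\theta\|\le 1/(2J)$. Let $\Phi(\theta)$ be the sum of these kernels over the powers of two $J\le X$. Then
\[
\sum_{1\le h\le X}e(h\theta)\ll \Phi(\theta).
\]
The Fourier coefficients of $\Phi$ are $O(\log X)$, and they vanish outside $[-X,X]$. The lemma follows on expanding $\bigl(\sum_z\Phi(\bfalp\cdot \bfphi(z))\bigr)^s$ and integrating over $\bfalp$.
\end{proof}

We bound $U_s(X)$ by choosing $z_1,\ldots ,z_s$ one at a time. Since $\tau_s(X)$ is symmetric in the $z_i$, we may first put each tuple in any convenient order, at the cost of a factor $s!$. We shall use the following observation. If the coordinate $h_j$ does not vanish identically on a lattice $W\subseteq \Z^j$, then $W\cap \Z^{j-1}$ has rank one less than $W$, and
\begin{equation}\label{4.3}
\det (W\cap \Z^{j-1})\le \det W.
\end{equation}
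Indeed, a vector completing a basis has distance at least $1$ from $\R^{j-1}$.

\begin{lemma}\label{lemma4.2}
Suppose that $\Lambda_j$ has a sublattice of rank $r$ and determinant at most $B$. Then $z_1,\ldots ,z_j$ may be permuted so that, for $1\le i\le r$, the lattice $\Lambda_{j-r+i}$ contains
\begin{enumerate}
\item[(a)] a sublattice of rank $i$ and determinant at most $B$, and
\item[(b)] a relation $\mathbf h$ with $|\mathbf h|\ll B^{1/i}$ and $h_{j-r+i}\ne 0$.
\end{enumerate}
If $\bfphi(z_1),\ldots ,\bfphi(z_k)$ are linearly independent, then the permutation may be chosen to fix the first $k$ indices.
\end{lemma}

\begin{proof} When $r\ge 1$, Minkowski's theorem gives a non-zero vector of size $O(B^{1/r})$ in the sublattice. Move an index in its support to position $j$. Under the final hypothesis, this index can be chosen to exceed $k$. Now intersect the sublattice with $\Z^{j-1}$, use \eqref{4.3}, and repeat.
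\end{proof}

\begin{lemma}\label{lemma4.3}
When $s+k\le 3D/10$, one has $U_s(X)\ll X^{s+\eps}$.
\end{lemma}

\begin{proof} Put $c=3/10$. Order each tuple by working downwards from $j=s$, as follows. So long as $W_j\ne \{\mathbf 0\}$, arrange that some $\mathbf h\in \Lambda_j$ has $|\mathbf h|\le X$ and $h_j\ne 0$. The process stops at an index $t\ge 0$ with $W_t=\{\mathbf 0\}$. At the cost of a factor $X^\eps$, we fix $t$, the ranks $r_j$, and dyadic ranges for the $B_j$. Write $r=r_s$ and $B=B_s$. By \eqref{4.2}, it suffices to show that the number of tuples with these data is $O(X^{s-r+\eps}B)$.\par

For $t<j\le s$, put $M_j=B_j/B_{j-1}$. We have $r_j>r_{j-1}$, and \eqref{4.1} and \eqref{4.2} give
\begin{equation}\label{4.4}
M_j\gg X^{r_j-r_{j-1}-1}\ge 1.
\end{equation}
Hence $B_j\ll B$. Multiplying the bounds \eqref{4.4}, we also see that the integer $u=r-(s-t)\ge 0$ satisfies $X^u\ll B$.\par

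We first count the choices for $z_j$ when $j>t$ and $z_1,\ldots ,z_{j-1}$ are given. There is a relation $\mathbf v\in \Lambda_j$, with $v_j\ne 0$, at distance $O(M_j)$ from the real span of $W_{j-1}$. When $r_j=r_{j-1}+1$, take a generator of $W_j$ modulo $W_{j-1}$. Otherwise \eqref{4.4} gives $M_j\gg X$, and the relation supplied by our ordering will serve.\par

Let $\Gamma$ be the orthogonal projection of $\Z^{j-1}$ onto the orthogonal complement of $W_{j-1}$. This lattice has rank $j-1-r_{j-1}\le t$ and determinant $1/B_{j-1}$, and it is generated by vectors of length at most $1$. By \eqref{3.1}, a ball of radius $O(M_j)$ about the origin contains $O(BM_j^t)$ of its points. The map $\mathbf h\mapsto \sum_{i<j}h_i\bfphi(z_i)$ descends to $\Gamma$. It sends one of these points to $|v_j|\bfphi(z_j)$, and $|v_j|\ll M_j$. Lemma \ref{lemma3.1} therefore shows that there are $O(X^\eps (BM_j^{t+k})^{1/D})$ choices for $z_j$. The product of the $M_j$ is $B$. Thus, given $z_1,\ldots ,z_t$, the number of choices for the remaining variables is
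\begin{equation}\label{4.5}
\ll X^\eps B^{(s+k)/D}\le X^\eps B^c.
\end{equation}

\par We next count $z_1,\ldots ,z_t$. By repeated use of \eqref{4.3}, the lattice $W_s\cap \Z^t$ has rank $u$ and determinant at most $B$. Reorder $z_1,\ldots ,z_t$ according to Lemma \ref{lemma4.2}. We count the first $t-u=s-r$ variables trivially. The $i$-th of the remaining $u$ variables is tied to its predecessors by a relation of size $O(B^{1/i})$. By Lemma \ref{lemma3.1}, applied with a cube for $\cK$, it has $O(X^\eps \min\{X,B^{c/i}\})$ possible values. Write $B=X^b$, so that $u\le b+o(1)$. Then
\[
\sum_{i=1}^u\min\{1,cb/i\}\le \int_0^b\min\{1,cb/v\}\d v+o(1)=cb(1+\log (1/c))+o(1).
\]
On combining this bound with \eqref{4.5}, we find that the number of tuples is
\[
\ll X^{s-r+\eps}B^{c(2+\log (1/c))}.
\]
Since $c(2+\log (1/c))=0.961\ldots <1$, the proof is complete.
\end{proof}

\section{Sharp estimates for large moments}
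Call $\mathbf z$ non-degenerate when the vectors $\bfphi(z_i)$ span $\R^k$. In this case $\Lambda_s$ has rank $s-k$. Its determinant is the Euclidean norm of the vector of $k\times k$ minors of $(\varphi_j(z_i))$, divided by the greatest common divisor of these minors (see \cite{Sch1967}). We first show, by an elementary argument, that this determinant is rarely much smaller than $X^D$.

\begin{lemma}\label{lemma5.1}
Suppose that $s\ge D+k$ and $1\le Z\le X$. Then the number of non-degenerate tuples $\mathbf z$ with $\det \Lambda_s\le X^D/Z$ is $O(X^{s+\eps}/Z)$.
\end{lemma}

\begin{proof} Divide the first $D+k$ variables into blocks of lengths $d_1+1,\ldots ,d_k+1$. Consider the matrix with rows $(\varphi_1(z_i),\ldots ,\varphi_j(z_i))$, where $z_i$ runs over the first $j$ blocks. Let $\omega_j$ be the largest absolute value of its $j\times j$ minors, and let $\gamma_j$ be their greatest common divisor. Put $\omega_0=\gamma_0=1$.\par

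Suppose that the first $j-1$ blocks are fixed, with $\omega_{j-1}\ne 0$. Take $j-1$ rows arising from these blocks, and append the row $(\varphi_1(z),\ldots ,\varphi_j(z))$. The determinant is a polynomial in $z$ of degree at most $d_j$. Its coefficient of $z^{d_j}$ is $a_j$ times the corresponding minor of order $j-1$, where $a_j$ is the leading coefficient of $\varphi_j$. One such polynomial $Q$ has leading coefficient $\pm a_j\omega_{j-1}$. An integral linear combination $R$ of them has leading coefficient $a_j\gamma_{j-1}$. Every $z$ in the $j$-th block satisfies
\begin{equation}\label{5.1}
|Q(z)|\le \omega_j\qquad \text{and}\qquad \gamma_j\mid R(z).
\end{equation}
We discard the $O(X^{s-1})$ tuples for which $R$ vanishes at the first member of this block. For the others we have $\omega_j\ne 0$, and this first member determines $\gamma_j$ up to $O(X^\eps)$ possibilities.\par

Define
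\[
Z_j=X^{d_j}\frac{\omega_{j-1}\gamma_j}{\omega_j\gamma_{j-1}}.
\]
We claim that when $1\le Y\le X$, a proportion $O(X^\eps/Y)$ of the choices for the $j$-th block have $Z_j\ge Y$. If $d_j=0$, then $j=1$ and $Z_1=1$, so the claim is clear. Otherwise fix the first member of the block and $\gamma_j$, and put $\gamma=\gamma_j/\gamma_{j-1}$. Factorising $Q$ over $\mathbb C$, we see from \eqref{5.1} that each member of the block lies in one of $d_j$ intervals of length $O(X(\gamma/Y)^{1/d_j})$. Next factorise $R$ over $\overline{\mathbb Q}_p$, for each prime $p\mid \gamma_j$. By \eqref{5.1}, some root $\zeta$ satisfies
\[
d_j\,{\rm ord}_p(z-\zeta)\ge {\rm ord}_p(\gamma/a_j).
\]
Thus $z$ lies in one of $O(X^\eps)$ residue classes to a modulus $\gg \gamma^{1/d_j}$. Each of the remaining $d_j$ members of the block therefore has $O(X^{1+\eps}Y^{-1/d_j})$ possible values, and the claim follows.\par

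Finally, we have $\det \Lambda_s\ge \omega_k/\gamma_k=X^D/(Z_1\cdots Z_k)$. Let $Y_j$ be the largest power of two not exceeding $\min\{X,\max\{1,Z_j\}\}$. Then $Y_1\cdots Y_k\gg Z$ for each tuple to be counted. Fix the $Y_j$, apply the claim to each block with $Y_j>1$, and count the other variables trivially. This gives the lemma.
\end{proof}

Define
\[
g=4k\log (2D)\qquad \text{and}\qquad \ell=\lceil 2g+\sqrt{gD}\,\rceil .
\]

\begin{lemma}\label{lemma5.2}
Suppose that
\begin{equation}\label{5.2}
\Bigl( 1-\frac{1}{\rm e}\Bigr) \Bigl( 1-\frac{g}{\ell}\Bigr) \Bigl( 1-\frac{1}{2D}\Bigr) (s-k-2\ell)\ge D.
\end{equation}
Then $U_s(X)\ll X^{2s-D-k+\eps}$.
\end{lemma}

\begin{proof} Suppose first that the $\bfphi(z_i)$ span a space of dimension $k'<k$. Once $k'$ of the $z_i$ giving a basis are chosen, the others are roots of a fixed non-zero polynomial. There are thus $O(X^{k'})$ such tuples, and each has $\tau_s(X)\ll X^{s-k'}$. Their total contribution is $O(X^s)$, which is acceptable.\par

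Now consider the non-degenerate tuples. Fix $r=r_s$ and a power of two $B=X^b$ with $B/2<B_s\le B$. Put
\[
m=s-k-r\qquad \text{and}\qquad x=D-b.
\]
Then $m\ge 0$, and \eqref{4.2} gives $\tau_s(X)\asymp X^{s-D-k+x-m}$. It suffices to show that the number of tuples with these data is
\begin{equation}\label{5.3}
O(X^{s-(x-m)+\eps}).
\end{equation}
This is trivial when $x\le m$. When $m=0$ we have $W_s=\Lambda_s$, so that Lemma \ref{lemma5.1} gives \eqref{5.3} for $0<x\le 1$. We may therefore suppose that $\max\{1,m\}<x\le D$. Note that \eqref{5.2} then gives $r\ge 2\ell$.\par

Order the tuple so that $|\det (\bfphi(z_1),\ldots ,\bfphi(z_k))|$ is maximal. By Cramer's rule, every $\bfphi(z_i)$ then lies in
\[
\mathcal Q=\{ \beta_1\bfphi(z_1)+\ldots +\beta_k\bfphi(z_k):|\boldsymbol \beta|\le 1\}.
\]
Order the other variables by applying Lemma \ref{lemma4.2} to $W_s$. Put $T=\lfloor r/\ell\rfloor-1$. For $1\le t\le T$, the $t$-th block will consist of the variables $z_{k+m+i}$ with $t\ell<i\le (t+1)\ell$.\par

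Consider one block. Put $\theta=b/(t\ell)$, and suppose that $m\theta<x$. Let $H$ be a sufficiently large constant multiple of $X^\theta$. For $t\ell\le i\le (t+1)\ell$, define $u_i$ by requiring that $X^{u_i}$ be the largest integral power of two not exceeding
\[
BH^{-i}\tau_{k+m+i}(H).
\]
Lemma \ref{lemma4.2}(a) and \eqref{3.1} give $\tau_{k+m+i}(H)\gg H^i/B$. The independence of the first $k$ vectors gives $\tau_{k+m+i}(H)\ll H^{m+i}$. Together with \eqref{4.1}, these bounds show that within the block
\begin{equation}\label{5.4}
-o(1)\le u_i\le u_{i-1}+o(1)\le D+o(1).
\end{equation}
At the cost of a factor $X^\eps$, we fix the numbers $u_i$ for all such blocks.\par

Let $z_j$ belong to the block, with $j=k+m+i$, and suppose that $z_1,\ldots ,z_{j-1}$ are given. Let $\nu$ be the number of values taken by $h_j$ on the relations $\mathbf h\in \Lambda_j$ with $|\mathbf h|\le H$. Then $\nu\ge 3$ by Lemma \ref{lemma4.2}(b), and also $\nu\gg \tau_j(H)/\tau_{j-1}(H)$. Two of these values differ by at most $2H/(\nu-1)$. By subtraction, we obtain $\mathbf h\in \Lambda_j$ with $|\mathbf h|\le 2H$ and $1\le h_j\le Y$, where $Y$ is a suitable constant multiple of $X^{u_{i-1}-u_i}$.\par

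Define $\pi(\mathbf v)=\sum_{l<j}v_l\bfphi(z_l)$, and put
\[
\cK=\{ \mathbf v\in \R^{j-1}:\text{$|\mathbf v|\le 2H$ and $\pi(\mathbf v)\in Y\mathcal Q$}\}.
\]
Then $h_j\bfphi(z_j)\in \pi(\Z^{j-1}\cap \cK)$. Once $v_{k+1},\ldots ,v_{j-1}$ are fixed, each of $v_1,\ldots ,v_k$ is confined to an interval of length $2Y$. Thus $\cK$ contains $O(H^{j-1-k}Y^k)$ integral points, and at least $\tau_{j-1}(H)$ of them lie in $\ker \pi$. By Lemma \ref{lemma3.1}, the number of choices for $z_j$ is
\begin{equation}\label{5.5}
\ll X^\eps \biggl( \frac{H^{j-1-k}Y^{2k}}{\tau_{j-1}(H)}\biggr)^{1/D}\ll X^{1+\eps-(x-m\theta+u_{i-1}-2k(u_{i-1}-u_i))/D}.
\end{equation}

\par Put $\eta=1/(2D)$, and call $i$ bad when $2k(u_{i-1}-u_i)>u_{i-1}+\eta$. For such $i$ we have
\[
u_i+\eta<\Bigl( 1-\frac{1}{2k}\Bigr) (u_{i-1}+\eta).
\]
By \eqref{5.4}, the block contains at most $2k\log (2D^2+1)+o(1)\le g$ bad indices. For each of the others, \eqref{5.5} allows $O(X^{1+\eps-(x-\eta-m\theta)/D})$ choices. We use this bound in each block for which $m\theta<x-\eta$, and we count all other variables trivially. The number of tuples is then $O(X^{s-S+\eps})$, where
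\[
S=\frac{\ell-g}{D}\sum_{t=1}^T\max \Bigl\{ 0,\,x-\eta-\frac{mb}{t\ell}\Bigr\} .
\]
The summand is non-negative and non-decreasing in $t$. The sum is therefore at least
\[
\int_{T/{\rm e}}^T\Bigl( x-\eta-\frac{mb}{v\ell}\Bigr) \d v=\Bigl( 1-\frac{1}{\rm e}\Bigr) T(x-\eta)-\frac{mb}{\ell}.
\]
We have $T\ell\ge s-k-2\ell-m$ and $(1-\eta)x\le x-\eta\le x$. Hence \eqref{5.2} yields
\[
S\ge x-\frac{mx}{D}-\frac{mb}{D}=x-m.
\]
This confirms \eqref{5.3} and proves the lemma.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Put $s_1=\lfloor 3D/10\rfloor-k$. If $s_1\ge 1$, then Lemmata \ref{lemma4.1} and \ref{lemma4.3} give $B_{s_1,k}(X;\bfphi)\ll X^{s_1+\eps}$. H\"older's inequality now yields \eqref{1.1} for $0<s\le s_1$.\par

Let $s_2$ be the least integer satisfying \eqref{5.2}. We have $g/\ell\le 1/2$ and $k\le g\ll D$, and so
\[
s_2\le \frac{\rm e}{{\rm e}-1}D+O(Dg/\ell+\ell)\le \frac{\rm e}{{\rm e}-1}D+C\sqrt{kD\log (2D)}
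\]
for an absolute constant $C\ge 1$. Lemmata \ref{lemma4.1} and \ref{lemma5.2} give $B_{s_2,k}(X;\bfphi)\ll X^{2s_2-D-k+\eps}$. Since the exponential sum has modulus at most $X^2$, the estimate \eqref{1.1} follows for all real $s\ge s_2$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
Write $f(\alpha)=\sum_{1\le h,z\le X}e(\alpha hz^d)$, so that
\[
R_{s,d}(n;X)=\int_0^1f(\alpha)^se(-n\alpha)\d\alpha .
\]
Put $Q=X^{1/10}$. Let $\mathfrak M$ be the union of the arcs $\|\alpha-a/q\|\le QX^{-d-1}$ with $1\le a\le q\le Q$ and $(a,q)=1$. When $\alpha\notin \mathfrak M$, Dirichlet's theorem supplies a reduced fraction with $|\alpha-a/q|\le q^{-2}$ and $Q<q\le X^{d+1}/Q$. Theorem \ref{theorem1.3} then gives $f(\alpha)\ll X^{2+\eps}Q^{-1/d}$. Applying Theorem \ref{theorem1.1} to the other $s-1$ factors, we see that the complement of $\mathfrak M$ contributes $O(X^{2s-d-1+\eps}Q^{-1/d})$.\par

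On $\mathfrak M$, we sort $h$ and $z$ into residue classes modulo $q$ to obtain
\[
f(a/q+\beta)=X^2\rho(q)v(X^{d+1}\beta)+O(XQ^2),
\]
where
\[
\rho(q)=q^{-1}\card\{ 1\le z\le q:q\mid z^d\}=\prod_{p^l\| q}p^{-\lceil l/d\rceil}
\]
and
\[
v(\gamma)=\int_0^1\!\!\int_0^1e(\gamma uw^d)\d u\d w\ll (1+|\gamma|)^{-1/d}.
\]
The measure of $\mathfrak M$ is $O(Q^3X^{-d-1})$, so the error term contributes $O(X^{2s-d-3/2})$. The main term gives $X^{2s-d-1}$ times the product of the truncations at height $Q$ of
\begin{equation}\label{5.6}
\mathfrak S(n)=\sum_{q=1}^\infty \rho(q)^s\sum_{\substack{1\le a\le q\\ (a,q)=1}}e(-na/q)\qquad \text{and}\qquad \mathfrak J(t)=\int_{-\infty}^\infty v(\gamma)^se(-t\gamma)\d\gamma ,
\end{equation}
with $t=nX^{-d-1}$. Our hypothesis ensures that $s\ge d+2$. The tail of the integral is therefore $O(Q^{-2/d})$. The series $\sum q^{1+1/(2d)}\rho(q)^s$ has Euler factors $1+O(p^{-3/2})$, so it converges, and the tail of $\mathfrak S(n)$ is $O(Q^{-1/(2d)})$. This proves the asymptotic formula, and shows that $\mathfrak S(n)\ll 1$.\par

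The series $\mathfrak S(n)$ is the product of the $p$-adic densities of solutions. Whenever some $z_i$ is coprime to $p$, the equation can be solved uniquely for $h_i$ modulo any power of $p$. Each density is thus at least $1-p^{-s}$, and so $\mathfrak S(n)\ge 1/\zeta(s)$. Finally, by Fourier inversion, $\mathfrak J$ is the density of $u_1w_1^d+\ldots +u_sw_s^d$, where the $u_i$ and $w_i$ are independent and uniform on $[0,1]$. Each summand has positive density on $(0,1)$, and hence $\mathfrak J$ is positive on $(0,s)$.
\end{proof}

\end{document}
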